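\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\title[Rectifiability for the evolutionary $p$-Laplace equation]{Riesz measures and parabolic rectifiability for the evolutionary $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p>2n/(n+1)$, and let $u\geq0$ be a continuous function which solves the evolutionary $p$-Laplace equation where it is positive. With no further hypothesis, we prove that $u$ has a unique blow-up at almost every zero, that the absolutely continuous part of its Riesz measure is carried by regular Lip(1,1/2) graphs, and that $\nabla u$ obeys a Fatou theorem. On parabolic Ahlfors-David regular sets, quantitative absolute continuity of Riesz measures implies parabolic uniform rectifiability. For $p>2$ we prove the converse for graphs, a nonlinear version of the theorem of Lewis and Murray.
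\end{abstract}
\maketitle

\section{Introduction}
Let $n\geq1$, write $z=(X,t)\in\R^n\times\R$, and consider the evolutionary $p$-Laplace equation
\begin{equation}\label{eq}
\partial_tu-\dv A(\nabla u)=0,\qquad A(\xi):=|\xi|^{p-2}\xi ,
\end{equation}
where $\nabla$ and $\dv$ act in $X$. \emph{Throughout the paper $2n/(n+1)<p<\infty$.} We call $u$ \emph{admissible} in an open set $U\subset\R^{n+1}$ if $u$ is continuous and non-negative in $U$, and a weak solution of \eqref{eq} in $\{u>0\}$. The main example is a non-negative solution in $\Omega\cap U$ which vanishes continuously on $\partial\Omega\cap U$ and is extended by zero. An admissible function is a subsolution. It therefore has a \emph{Riesz measure} $\mu\geq0$, supported in $\{u=0\}$ and defined by
\begin{equation}\label{riesz}
\int\chi\,d\mu=\int\bigl(u\,\partial_t\chi-A(\nabla u)\cdot\nabla\chi\bigr)\,dz,\qquad\chi\in C_0^\infty(U).
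\end{equation}
If $p=2$ and $u$ is a Green function, then $\mu$ is a caloric measure, up to the direction of time. This paper is about the relation between the absolute continuity of $\mu$ and the geometry of the set which carries it.

For the Laplace equation, absolutely continuous harmonic measure is rectifiable in every open set \cite{AHM}; the proof uses Riesz transforms. For the stationary $p$-Laplace equation, the Riesz measure is an $A_\infty$ weight in Lipschitz domains \cite{LN}, and on Ahlfors-David regular sets a weak-$A_\infty$ condition forces uniform rectifiability \cite{LV,HLMN}.

For the heat equation, caloric measure can be singular on a Lip(1,1/2) graph \cite{KW}. Lewis and Murray \cite{LM} proved that it is an $A_\infty$ weight when the graph is \emph{regular}, that is, has half a time derivative in BMO. Bortz, Hofmann, Martell and Nystr\"om proved the converse \cite{BHMN1}. They then showed that the weak-$A_\infty$ property implies parabolic uniform rectifiability for corkscrew domains with time-symmetric Ahlfors-David regular boundary \cite{BHMN2}. Further linear results are in \cite{BHHW,MMP}. Qualitative absolute continuity on graphs is treated in \cite{BEFS}, where parabolic analogues of \cite{AHM} are raised as a problem.

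Much less is known for \eqref{eq} when $p\neq2$. Estimates for $\mu$ in cylinders were obtained in \cite{AKN}. The closest work, and our starting point, is that of Nystr\"om \cite{N}. For $p>2$ he proves square function estimates for solutions with non-vanishing gradient. He deduces that a Lip(1,1/2) graph $\Sigma$ is locally regular, and that $\nabla u$ has non-tangential limits on it, provided that
\begin{equation}\label{nys}
|\nabla u|\approx1\quad\text{and}\quad u\approx\dist(\cdot,\Sigma)\qquad\text{at every point above }\Sigma .
\end{equation}
If also $\partial_{x_n}u\gtrsim1$, he identifies $\mu$. As he points out, it is not clear when such conditions can be verified.

Our first theorem assumes nothing about the solution or its zero set. Let $C(z,r)$ be the parabolic cylinder with center $z$ and radius $r$, and let $\cH$ be the $(n+1)$-dimensional parabolic Hausdorff measure. On Lip(1,1/2) graphs, let $\sigma$ be the area of the time slices integrated in time. For $z_0=(X_0,t_0)$ put $u_{z_0,r}(X,t):=r^{-1}u(X_0+rX,t_0+r^2t)$.

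\begin{theorem}\label{T1}
Let $u$ be admissible in $U$. There is a Borel set $Z$ with $\cH(Z)=0$ such that the following hold.
\begin{enumerate}
\item[(a)] If $u(z)=0$ and $z\notin Z$, then there are $a_\pm\geq0$ and a unit vector $\nu\in\R^n$ such that
\[
u_{z,r}\to u_z:=a_+(\nu\cdot X)_++a_-(\nu\cdot X)_-,\qquad\nabla u_{z,r}\to\nabla u_z ,
\]
in $L^p_{\rm loc}(\R^{n+1})$ as $r\to0$.
\item[(b)] The set $R$ of those $z$ in {\rm(a)} for which $u_z\not\equiv0$ is contained in countably many regular Lip(1,1/2) graphs, and
\[
\mu|_R=(a_+^{p-1}+a_-^{p-1})\,\sigma|_R .
\]
Moreover $\mu(F\setminus(R\cup Z))=0$ for every Borel set $F\subset U$ with $\cH(F)<\infty$.
\item[(c)] Suppose that $u$ solves \eqref{eq} in an open set $\Omega\subset U$. If $z\in\partial\Omega$ is as in {\rm(a)} and $c>0$, then $\nabla u(z')-\nabla u_z(z'-z)\to0$ as $z'\to z$ with $\dist(z',\Omega^c)\geq c\|z'-z\|$.
\end{enumerate}
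\end{theorem}

In particular, if $\cH(F)<\infty$ and $\mu|_F\ll\cH$, then $\mu|_F$ is carried by countably many regular Lip(1,1/2) graphs. This is the analogue of \cite{AHM} for \eqref{eq}.

For the quantitative version, let $\Sigma$ be parabolic Ahlfors-David regular (ADR), and write $\Delta(z,r):=\Sigma\cap C(z,r)$ for $z\in\Sigma$. We say that $\Delta(z,r)$ is \emph{$(p,L)$-charged} if there are an admissible function $u$ in $C(z,2r)$ and a Borel set $G\subset\Delta(z,r)$ with
\begin{equation}\label{charged}
u\leq Lr,\qquad\cH(G)\geq L^{-1}r^{n+1},\qquad\mu\geq L^{-1}\cH|_G .
\end{equation}
This is a weak form of the $A_\infty$ condition. For example, it holds if $u\lesssim r$, $\mu(\Delta(z,r))\gtrsim r^{n+1}$, and $\mu$ has a density $k$ on $\Delta(z,r)$ with $\fint k^q\,d\cH\lesssim1$ for some $q>1$.

\begin{theorem}\label{T2}
Let $\Sigma$ be parabolic ADR with constant $M$. If every $\Delta(z,r)$ is $(p,L)$-charged, then $\Sigma$ is parabolic uniformly rectifiable, with constants depending only on $n,p,M,L$.
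\end{theorem}

\begin{corollary}\label{C1}
Let $\Sigma$ be parabolic ADR with constant $M$, let $z_0\in\Sigma$, and let $u$ be admissible in $C(z_0,r_0)$. Assume that one of the following holds in $C(z_0,r_0)$:
\begin{enumerate}
\item[(i)] $u\leq Lr_0$ and $L^{-1}\cH|_\Sigma\leq\mu\leq L\,\cH|_\Sigma$;
\item[(ii)] $u\leq L\dist(\cdot,\Sigma)$, and $\sup_{C(z,r)}u\geq r/L$ whenever $z\in\Sigma$ and $C(z,r)\subset C(z_0,r_0)$.
\end{enumerate}
Then $\Sigma$ is locally parabolic uniformly rectifiable in $C(z_0,r_0/c)$, where $c=c(n,M)$, with constants depending only on $n,p,M,L$.
\end{corollary}

Thus neither the graph structure nor the gradient condition in \eqref{nys} is needed in \cite[Theorem 1.3]{N}. In the degenerate case we also go from geometry to measure.

\begin{theorem}\label{T3}
Let $p>2$, and let $\Omega$ be the domain above a Lip(1,1/2) graph $\Sigma$ with constant $b_1$.
\begin{enumerate}
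\item[(a)] Suppose that $\Sigma$ is regular. Let $u\geq0$ solve \eqref{eq} in $\Omega\cap U$ and vanish continuously on $\Sigma\cap U$. Then $\nabla u$ has a non-tangential limit, normal to $\Sigma$, at $\sigma$-a.e. point of $\Sigma\cap U$, and
\[
d\mu=|\nabla u|^{p-1}d\sigma,\qquad|\nabla u|\in L^q_{\rm loc}(\Sigma\cap U,\sigma)\quad\text{for some }q=q(n,p,b_1)>p-1 .
\]
\item[(b)] $\Sigma$ is regular if and only if there is $L$ such that every $\Delta(z,r)$ is $(p,L)$-charged.
\end{enumerate}
\end{theorem}

Part (a) contains \cite[Theorem 1.4]{N} with all its non-degeneracy and growth assumptions removed. One cannot add that $\sigma\ll\mu$, because of the finite speed of propagation. We do not treat the converse direction for $p<2$, or for sets other than graphs.

We comment on the proofs. The zero set of $u$ may have many pieces of tiny capacity, and $\nabla u$ may vanish. We therefore work with a smooth function $w$ glued together from local solutions. By $L^1$-contraction, the gluing error is \emph{linear} in $\mu$ wherever $|\nabla w|$ is not small, and so it is summable. We prove a square function estimate for $w$ by integration by parts, in the tradition of \cite{LV,N}, with a weight which vanishes for small gradients. The use of level sets to produce regular graphs comes from \cite{BHMN1}. Stopping time graphs come from \cite{DS1}, and stopping on the gradient of a Green function appears in \cite{BHMN2}. Here the stopping time is run in hodograph coordinates, which supply dyadic cubes even when the zero set has no structure. Theorem \ref{T3} rests on a logarithmic estimate for supersolutions, related to the elliptic estimates in \cite{FLM}. We combine it with an intrinsic stopping time as in \cite{KL} and an exponential change of time as in \cite{DGV}.

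\subsection{Organization of the paper}
Section \ref{S2} collects definitions and known results. In Section \ref{S3} we show that bounded density of $\mu$ gives linear growth of $u$. Section \ref{S4} contains the square function estimate, and Section \ref{S5} the construction of the graphs. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S6}, and Theorem \ref{T3} in Section \ref{S7}.

\section{Preliminaries}\label{S2}
\subsection{Notation}
Distances and the measure $\cH$ refer to $\|(X,t)\|:=\max\{|X|,|t|^{1/2}\}$. The open balls of this metric are the cylinders $C(z,r)$, and $C_r:=C(0,r)$. Dilations of points and cylinders are parabolic, so that $rz=(rX,r^2t)$. We write $\partial^k$ for any derivative of parabolic order $k$, a time derivative counting twice. When a spatial direction $e_n$ has been chosen, we write $z=(x,x_n,t)$ and $y=(x,t)$.

The upper density of a Radon measure $m$ at $z$ is $\limsup_{r\to0}r^{-n-1}m(C(z,r))$. We use three standard covering facts. The upper density is finite $\cH$-a.e. It vanishes $\cH$-a.e. on every Borel set of $m$-measure zero. If it is at most $s>0$ on $F$, then $m(F)\leq C(n)s\,\cH(F)$.

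\subsection{Parabolic uniform rectifiability}
A closed set $\Sigma$ is parabolic ADR with constant $M$ if $M^{-1}r^{n+1}\leq\cH(\Delta(z,r))\leq Mr^{n+1}$ for all $z\in\Sigma$ and $r>0$. Put
\[
\beta_\Sigma(z,r)^2:=\inf_P\fint_{\Delta(z,r)}\frac{\dist(\cdot,P)^2}{r^2}\,d\cH ,
\]
where $P$ runs over hyperplanes parallel to the $t$-axis. Following \cite{HLN1,HLN2}, $\Sigma$ is parabolic uniformly rectifiable if
\begin{equation}\label{UR}
\int_0^r\int_{\Delta(z,r)}\beta_\Sigma(\cdot,s)^2\,d\cH\,\frac{ds}s\leq Cr^{n+1}\qquad(z\in\Sigma,\ r>0).
\end{equation}
It is locally so in a cylinder $Q$ if \eqref{UR} holds whenever $C(z,r)\subset Q$.

We use the John-Nirenberg lemma for Carleson measures \cite[Lemma IV.1.12]{DS2} in the following form. Suppose that every $\Delta(z,r)$ contains a set $E$ with
\begin{equation}\label{JN}
\cH(E)\geq cr^{n+1},\qquad\int_E\int_0^{cr}\beta_\Sigma(\cdot,s)^2\,\frac{ds}s\,d\cH\leq Cr^{n+1}.
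\end{equation}
Then \eqref{UR} holds. For a given surface ball, only the surface balls in a fixed dilate of it are needed.

\subsection{Regular Lip(1,1/2) graphs}
A function $\psi(x,t)$ is Lip(1,1/2) with constant $b_1\geq1$ if $|\psi(x,t)-\psi(x',s)|\leq b_1(|x-x'|+|t-s|^{1/2})$. Graphs $\{x_n=\psi(x,t)\}$ may be taken in any orthonormal spatial coordinates. On a graph, $d\sigma=(1+|\nabla_x\psi|^2)^{1/2}dy$ is comparable to $\cH$. The function $\psi$ is regular if $D_t^{1/2}\psi$ belongs to parabolic BMO.

Let $\beta_\psi(y,r)^2$ be the infimum of $r^{-2}\fint_{\|y'-y\|<r}|\psi-\ell|^2\,dy'$ over affine functions $\ell$ of $x$. For a Lip(1,1/2) function the following are equivalent, with control of the constants: $\psi$ is regular; its graph satisfies \eqref{UR}; $\beta_\psi^2\,dy\,dr/r$ is a Carleson measure. See \cite{H,HL,HLN1,HLN2}. These conditions are also equivalent to
\begin{equation}\label{Str}
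[\psi]:=\sup\frac1{r^{n+1}}\int_B\int_J\int_J\frac{|\psi(x,t)-\psi(x,s)|^2}{|t-s|^2}\,ds\,dt\,dx<\infty ,
\end{equation}
where $B\times J$ runs over parabolic balls and $r$ is the radius; compare \cite{DDH}. Indeed, the Carleson condition gives \eqref{Str} on subtracting the same affine function from both terms when $|t-s|\approx4^{-k}$. The converse follows from Dorronsoro's theorem \cite{Do} on each time slice.

A regular $\psi$ is differentiable at a.e. $y_0$, in the sense that $\psi(y)=\psi(y_0)+\nabla_x\psi(y_0)\cdot(x-x_0)+o(\|y-y_0\|)$; see \cite[Theorem 3.10]{O}.

\subsection{Weak solutions}
Solutions, subsolutions and supersolutions are continuous weak ones, with spatial gradient in $L^p_{\rm loc}$. An admissible $u$ is a subsolution because the functions $(u-\eps)_+$ are, with uniform energy bounds. We use the comparison principle, and the solvability of the Cauchy-Dirichlet problem in cylinders with continuous data \cite{DB,KiLi,BBGP}.

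If $v$ is a solution in $C_1$ and $\sup_t\fint_{B(0,1)}|v(\cdot,t)|\leq L$, then for $z,z'\in C_{9/10}$,
\begin{equation}\label{reg}
\begin{gathered}
|v(z)|+|\nabla v(z)|\leq C,\qquad|\nabla v(z')-\nabla v(z)|\leq C\|z'-z\|^\gamma,\\
|v(z')-v(z)-\nabla v(z)\cdot(X'-X)|\leq C\|z'-z\|^{1+\gamma},
\end{gathered}
\end{equation}
where $C$ and $\gamma>0$ depend on $n,p,L$. For the bound on $|v|$, which uses $p>2n/(n+1)$, see \cite[Chapter V, Sections 4 and 5]{DB}. For the gradient, see \cite[Chapters VIII and IX]{DB}. The last estimate follows from the others and from
\begin{equation}\label{osc}
\osc_{C(z,r)}(v-\xi\cdot X)\leq C(n)\,r\sup_{C(z,r)}\bigl(|\nabla v-\xi|+|A(\nabla v)-A(\xi)|\bigr),
\end{equation}
which is obtained by testing \eqref{eq} with a bump function of $X$. Where $|\nabla v|$ is bounded below, Schauder theory gives smoothness and interior bounds for all derivatives; see \cite[Section 5]{N}.

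\section{Estimates for the evolutionary $p$-Laplace equation}\label{S3}

\begin{lemma}\label{cacc}
If $u$ is admissible and $u\leq\Lambda r$ in $C(z,3r/2)$, then for all $s>0$,
\[
\mu(C(z,r))+\frac1s\int_{C(z,r)\cap\{u<s\}}|\nabla u|^p\leq C(n,p)(\Lambda+\Lambda^{p-1})\,r^{n+1}.
\]
\end{lemma}
\begin{proof}
By Caccioppoli's inequality, the mean of $|\nabla u|^p$ over $C(z,5r/4)$ is at most $C(\Lambda^2+\Lambda^p)$. Hence the mean of $|\nabla u|^{p-1}$ is at most $C(\Lambda+\Lambda^{p-1})$. For the first term, insert a cutoff $\chi$ in \eqref{riesz}. For the second, test the equation with $\chi\min\{(u-\eps)_+,s\}$ and let $\eps\to0$. This gives $\int_{\{u<s\}}\chi|\nabla u|^p\leq s\int(|\nabla u|^{p-1}|\nabla\chi|+u|\partial_t\chi|)$.
\end{proof}

Let $u$ be a subsolution in a cylinder $Q$, continuous on $\overline Q$. Its \emph{replacement} in $Q$ is the solution $v$ with the same values on the parabolic boundary.

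\begin{lemma}\label{repl}
We have $v\geq u$, and
\[
\sup_t\int(v-u)\,dX\leq\mu(Q),\qquad\int_Q(A(\nabla v)-A(\nabla u))\cdot\nabla(v-u)\leq\mu(Q)\sup_Q(v-u).
\]
\end{lemma}
\begin{proof}
The first claim is the comparison principle. We have $\partial_t(v-u)-\dv(A(\nabla v)-A(\nabla u))=\mu$. After mollifying in time, test with $\min\{(v-u-\eps)_+/\eps,1\}$ and with $(v-u-\eps)_+$. Both vanish near the parabolic boundary. Use the monotonicity of $A$ and let $\eps\to0$.
\end{proof}

The next proof iterates comparison estimates in intrinsic cylinders, a scheme familiar from nonlinear potential theory \cite{KM}.

\begin{lemma}\label{growth}
Let $u$ be admissible near $\overline{C(z,r)}$. Assume that $u(z)=0$, that $u\leq Lr$ in $C(z,r)$, and that $\mu(C(z,s))\leq Ls^{n+1}$ for $0<s\leq r$. Then $u(z')\leq C(n,p,L)\|z'-z\|$ in $C(z,r)$.
\end{lemma}
\begin{proof}
For $\Lambda\geq1$ let $m:=\min\{1,\Lambda^{(p-2)/p}\}$ and
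\[
T_{\Lambda,\tau}u(X,t):=(\Lambda\tau)^{-1}u(m\tau X,\Lambda^{2-p}m^p\tau^2t).
\]
This scaling preserves \eqref{eq}, and $\Lambda^{2-p}m^p\leq1$. The Riesz measure of $T_{\Lambda,\tau}u$ gives $C_s$ mass at most $\mu(C_{\tau s})/(\Lambda m^n\tau^{n+1})$. Since $p>2n/(n+1)$, the factor $\Lambda m^n$ is a positive power of $\Lambda$.

Let $\tau>0$ be small and put $\delta:=|B(0,1)|\tau^{n+1}/2$. Let $\mathcal S$ be the class of subsolutions in $C_1$, of any sign and continuous on $\overline{C_1}$, such that
\[
\sup_t\fint_{B(0,1)}|u(\cdot,t)|\leq1,\qquad\mu(C_s)\leq\delta s^{n+1}\quad(0<s\leq1).
\]
Let $u\in\mathcal S$, with replacement $v$ in $C_1$. By Lemma \ref{repl}, \eqref{reg} applies to $v$ with $L=2$. Thus $|v(0)|\leq K$ and $|v-v(0)|\leq K\tau$ on $C_\tau$, where $K=K(n,p)\geq1$. Take $\Lambda=2K$. By Lemma \ref{repl}, the means of $|T_{\Lambda,\tau}(u-v(0))|$ over the time slices of $C_1$ are at most
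\[
\frac1{\Lambda\tau}\Bigl(K\tau+\frac\delta{|B(0,1)|(m\tau)^n}\Bigr)\leq1 .
\]
So we can define $u_k\in\mathcal S$, with replacements $v_k$, by $u_0:=u$ and $u_{k+1}:=T_{\Lambda,\tau}(u_k-v_k(0))$. The mean of $|u(\cdot,0)-\sum_{k<N}(\Lambda\tau)^kv_k(0)|$ over $B(0,(m\tau)^N)$ is at most $(\Lambda\tau)^N$. If $\Lambda\tau\leq1/2$, the continuity of $u$ gives
\[
|u(0)-v(0)|\leq2K\Lambda\tau .
\]

Suppose now that also $0\leq u\leq1$ and $u(0)=0$. Since $v\geq u\geq0$, \eqref{reg} gives, for $(X,t)\in C_s$ and $s\leq1/2$,
\[
u(X,t)\leq v(X,t)+v(-X,t)\leq4K\Lambda\tau+Cs^{1+\gamma}.
\]
Fix first $s$ and then $\tau$, depending on $n$ and $p$, so that the right side is at most $s$. Then $T_{1,s}u$ satisfies the same assumptions as $u$. By iteration, $u(z')\leq\|z'\|/s$ in $C_1$. In the situation of the lemma, apply this to $T_{\Lambda',r}(u(z+\cdot))$ with $\Lambda'=\Lambda'(n,p,L)$ large.
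\end{proof}

\section{Square function estimates}\label{S4}
In this section and the next we assume that
\begin{equation}\label{H}
u\text{ is admissible in }C_{20},\quad\emptyset\neq E\subset\overline{C_1}\text{ is compact},\quad u\leq Ld,\text{ where }d:=\dist(\cdot,E).
\end{equation}
Here $L\geq1$, and $u$ may have many zeros outside $E$. We fix $\theta\in(0,1)$. Implicit constants depend only on $n,p,L,\theta$, and on the order of any derivative involved.

\subsection{A smooth substitute for $u$}
Let $0<\kappa\leq10^{-3}$. Choose a maximal family of points $z_i\in\{0<d<3\}$ such that the cylinders $\frac1{10}B_i$ are disjoint, where $d_i:=d(z_i)$ and $B_i:=C(z_i,\kappa d_i)$. The $\frac12B_i$ cover $\{0<d<3\}$, and the $B_i$ have overlap at most $C(n)$. Let $\{\varphi_i\}$ be a partition of unity on $\{0<d<3\}$, subordinate to $\{B_i\}$, with $|\partial^k\varphi_i|\leq C(n,k)(\kappa d_i)^{-k}$.

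Let $v_i$ be the replacement of $u$ in $C(z_i,d_i/2)$, so that $0\leq u\leq v_i\leq2Ld_i$. Put
\[
\xi_i:=\nabla v_i(z_i),\qquad\ell_i:=v_i(z_i)+\xi_i\cdot(X-X_i),\qquad\mu_i:=d_i^{-n-1}\mu(C(z_i,3d_i/4)).
\]
Let $\vartheta:=c(n)\theta$, with $c(n)$ small. By \eqref{reg} we can fix $\kappa$ so that
\begin{equation}\label{kap}
|\nabla v_i-\xi_i|\leq\vartheta,\qquad|v_i-\ell_i|\leq\vartheta\kappa d_i\qquad\text{on }4B_i .
\end{equation}
Call $j$ a \emph{neighbour} of $i$ if $z_j\in C(z_i,d_i/10)$. In that case $C(z_j,d_j/2)\subset C(z_i,3d_i/4)$, and Lemma \ref{repl} gives
\begin{equation}\label{L1}
\int|v_i-v_j|\,dX\leq2\mu_id_i^{n+1}\quad\text{on every time slice of }C(z_i,d_i/4).
\end{equation}
Call $i$ \emph{good} if $\mu_i\leq\eps_0$ and $d_i\leq1$, and \emph{bad} otherwise. By \eqref{reg}, \eqref{L1} and interpolation, we can fix $\eps_0\in(0,1)$ so that, for good $i$ and all its neighbours $j$,
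\begin{equation}\label{eps0}
|\nabla v_i-\nabla v_j|\leq\vartheta,\qquad|v_i-v_j|\leq\vartheta\kappa d_i\qquad\text{on }C(z_i,d_i/4).
\end{equation}
We also take $\eps_0$ so small that, for good $i$, the mean of $v_i-u$ over each time slice of $B_i$ is at most $\vartheta\kappa d_i$. Call $i$ \emph{active} if it is good and $|\xi_i|\geq\theta/3$. On $\{0<d<3\}$ define
\[
w:=\sum_{|\xi_j|\geq\theta/4}\varphi_jv_j+\sum_{|\xi_j|<\theta/4}\varphi_j\ell_j ,
\]
and where $\nabla w\neq0$ put $f:=\partial_tw-\dv A(\nabla w)$.

\begin{lemma}\label{w}
The function $w$ is smooth, and $|\partial^kw|\lesssim d^{1-k}$ for $k\geq0$. If $i$ is good, then $|\nabla w-\xi_i|\leq\theta/10$ on $B_i$. If $i$ is active, then on $B_i$,
\begin{equation}\label{lin}
w\approx d,\qquad|\partial^k(w-v_i)|\lesssim\mu_id^{1-k},\qquad d|f|+d^2|\nabla f|\lesssim\mu_i .
\end{equation}
\end{lemma}
\begin{proof}
The first claim follows from \eqref{kap} and Schauder estimates. The second follows from \eqref{kap} and \eqref{eps0}, which give $|\nabla w-\xi_i|\leq C(n)\vartheta$ on $B_i$.

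Let $i$ be active and let $B_j$ meet $B_i$. Then $j$ is a neighbour of $i$, and $|\nabla v_j-\xi_i|\leq2\vartheta$ on $4B_i$. In particular $|\xi_j|\geq\theta/4$, so $w=\sum\varphi_jv_j$ on $B_i$. Since $v_j\geq0$ on $4B_i$, moving in the direction $-\xi_i$ shows that $v_j\geq\theta\kappa d_i/4$ on $B_i$. Thus $w\approx d$. On $3B_i$, the difference $v_j-v_i$ solves a linear, uniformly parabolic equation whose coefficients are smooth, with scale-invariant bounds. Hence \eqref{L1} gives $|\partial^k(v_j-v_i)|\lesssim\mu_id_i^{1-k}$ on $B_i$. The rest of \eqref{lin} follows because $v_i$ solves \eqref{eq}.
\end{proof}

\begin{lemma}\label{pack}
Let $z\in E$ and $r,s>0$. With all sums restricted to $z_i\in C(z,r)$,
\[
\sum\mu_id_i^{n+1}+\sum_{i\ {\rm bad}}d_i^{n+1}+\sum_{i\ {\rm active},\ s\leq d_i\leq2s}d_i^{n+1}\lesssim r^{n+1}.
\]
\end{lemma}
\begin{proof}
We may assume $r\leq5$. The cylinders $C(z_i,3d_i/4)\subset C(z,2r)$ have bounded overlap, so Lemma \ref{cacc} bounds the first sum. The bound for the second follows, since only boundedly many indices have $d_i>1$. If $i$ is active, the mean of $|u-\ell_i|$ over each time slice of $B_i$ is at most $2\vartheta\kappa d_i$. Poincar\'e's inequality then gives $\fint_{B_i}|\nabla u|^p\gtrsim1$. If also $s\leq d_i\leq2s$, then $u<3Ls$ on $B_i$. So the third sum is at most a multiple of $s^{-1}\int_{C(z,2r)\cap\{u<3Ls\}}|\nabla u|^p$, and Lemma \ref{cacc} applies.
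\end{proof}

\subsection{The Carleson measure estimate}
Where $\nabla w\neq0$, set
\[
\alpha:=d|\nabla^2w|+d|\partial_tw|+d^2|\nabla\partial_tw|+d|\nabla f|^{1/2}.
\]
Let $\alpha_i:=1$ if $i$ is bad, $\alpha_i:=\sup_{\frac12B_i}\alpha$ if $i$ is good and $|\xi_i|\geq\theta$, and $\alpha_i:=0$ otherwise.

\begin{proposition}\label{SF}
If $z\in E$ and $r>0$, then $\sum_{z_i\in C(z,r)}\alpha_i^2d_i^{n+1}\lesssim r^{n+1}$.
\end{proposition}
\begin{proof}
Let $g(\rho):=(\rho-\theta/2)_+^q$, where $q=q(n,p)\geq5$ is large, and put
\[
G(\xi):=g(|\xi|),\qquad F(\xi):=\xi\cdot G'(\xi)-G(\xi).
\]
The functions $A,F,G$ and their derivatives in $\xi$, denoted by primes, are evaluated at $\nabla w$. Define
\[
V:=w\,A'\nabla[F(\nabla w)]-(p-1)FA+p\,w\,(\partial_tw)\,G',\qquad V_0:=w\,(F+pG).
\]
These vanish where $|\nabla w|\leq\theta/2$, and $|V|+|V_0|/d\lesssim1$. Write $H:=\nabla^2w$. Differentiating the equation $\partial_tw=\dv A+f$, we get
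\[
\dv(A'\nabla[F(\nabla w)])-\partial_t[F(\nabla w)]=\operatorname{tr}(F''HA'H)-F'\cdot\nabla f .
\]
We also have $A'\nabla w=(p-1)A$ and $\nabla w\cdot G'=F+G$. In $\dv V-\partial_tV_0$, the terms containing $\nabla[F(\nabla w)]\cdot A$ cancel, as do those containing $G'\cdot\nabla\partial_tw$. The remaining multiples of $\partial_tw$ without a factor $w$ have total coefficient $-(p-1)F+p(F+G)-(F+pG)=0$. Therefore
\begin{equation}\label{id}
\dv V-\partial_tV_0=w\mathcal Q+(p-1)Ff-wF'\cdot\nabla f+p\,wf\operatorname{tr}(G''H),
\end{equation}
where $\mathcal Q:=\operatorname{tr}(F''HA'H)+p\operatorname{tr}(A'H)\operatorname{tr}(G''H)$.

To estimate $\mathcal Q$ at a point, rotate so that $\nabla w=\rho e_n$. Then $A'$, $G''$ and $F''$ are diagonal. Their first $n-1$ entries are $\rho^{p-2}$, $g'/\rho$ and $g''$, and their last entries are $(p-1)\rho^{p-2}$, $g''$ and $g''+\rho g'''$. We have $0\leq g'/\rho\leq g''$ and $\rho g'''\geq(q-2)g''$. Expanding the product of the traces and discarding its two squares, we find
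\[
\mathcal Q\geq\rho^{p-2}g''\Bigl(\min\{1,p-1\}\bigl(|H|^2+(q-2)H_{nn}^2\bigr)-p^2\sqrt n\,|H||H_{nn}|\Bigr)\geq c\rho^{p-2}g''|H|^2
\]
if $q$ is large. Let $\mathcal A$ be the union of the $B_i$ with $i$ good and $|\xi_i|\geq\theta$. A point where $|\nabla w|\geq\theta/2$ lies only in bad or active $B_i$. Thus \eqref{id} and Lemma \ref{w} yield
\begin{equation}\label{ineq}
\dv V-\partial_tV_0\geq c\,d|\nabla^2w|^21_{\mathcal A}-\frac Cd\Bigl(\sum_i\mu_i1_{B_i}+\sum_{i\ {\rm bad}}1_{B_i}\Bigr).
\end{equation}

Let $\chi$ be a cutoff equal to $1$ on $C(z,2r)$ and supported in $C(z,3r)$. Multiply \eqref{ineq} by $\chi\sum_{s\leq d_i\leq2}\varphi_i$ and integrate by parts. Derivatives of $\chi$ contribute $O(r^{n+1})$. Derivatives of the sum are supported where $d\approx s$ or $d\approx1$. They contribute at most $C\sum d_i^{n+1}$, summed over bad or active $i$ of these sizes with $z_i\in C(z,4r)$. By Lemma \ref{pack}, letting $s\to0$,
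\[
\int_{\mathcal A\cap C(z,2r)}d|\nabla^2w|^2\lesssim r^{n+1}.
\]

Finally, let $i$ be good with $|\xi_i|\geq\theta$. For every affine function $\ell$ of $X$, the function $v_i-\ell$ is annihilated by $\partial_t-\operatorname{tr}(A'(\nabla v_i)\nabla^2)$. Also $|\partial_tv_i|\lesssim|\nabla^2v_i|$. Interior estimates, Poincar\'e's inequality and \eqref{lin} give $\alpha_i^2\lesssim\mu_i+d_i^2\fint_{B_i}|\nabla^2w|^2$. Summing and using Lemma \ref{pack} completes the proof.
\end{proof}

The next lemma takes the place of a pointwise lower bound for the gradient.

\begin{lemma}\label{nondeg}
Let $\delta\in(0,1)$, and let $\theta$ be small, depending on $n,p,L,\delta$. If $z\in E$, $0<r\leq1$ and $\sup_{C(z,r)}u>\delta r$, then there is $i$ with $z_i\in C(z,2r)$ and $d_i\geq\delta r/(16L)$ such that $i$ is bad or $|\xi_i|\geq4\theta$.
\end{lemma}
\begin{proof}
Suppose not. Choose $z'\in C(z,r)$ with $u(z')>\delta r$. Follow the segment from $z'$ to $z$ up to the first point $z''$ where $d=\delta r/(8L)$. Suppose that $B_i$ meets $[z',z'']$. Then $i$ is good, and each point of $C(z_i,d_i/12)$ lies in $B_j$ for a neighbour $j$ with $|\xi_j|<4\theta$. By \eqref{kap} and \eqref{eps0}, $|\nabla v_i|\leq5\theta$ on $C(z_i,d_i/12)$. By \eqref{osc}, $v_i$ oscillates there by at most $C(n,p)(\theta+\theta^{p-1})r$.

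Divide $[z',z'']$ into $N=N(\delta/L)$ steps of parabolic length at most $\delta r/(400L)$. For each division point choose a $B_i$ containing it. Consecutive indices are neighbours. The first function $v_i$ exceeds $\delta r$ at $z'$, and the last is at most $2Ld_i\leq\delta r/2$. Using \eqref{eps0} at each step, we get $\delta/2\leq C(n,p)N(\theta+\theta^{p-1})$. This is false for small $\theta$.
\end{proof}

\section{Construction of regular Lip(1,1/2) graphs}\label{S5}
We keep the setting of Section \ref{S4} and fix $\eta\in(0,\theta/10)$. Constants may now also depend on $\eta$. Let $K$ be large and $\eps\in(0,1)$ small, as determined in Lemma \ref{lift}. Call $i$ \emph{exceptional} if there is $j$ with
\[
\alpha_j\geq\eps,\qquad\|z_i-z_j\|\leq Kd_i,\qquad d_j\geq d_i/K .
\]
Bad indices are exceptional. Each $j$ accounts for boundedly many $i$, and these have $d_i\approx d_j$. By Proposition \ref{SF},
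\begin{equation}\label{exc}
\sum_{i\ {\rm exceptional}}d_i^{n+1}\lesssim1 .
\end{equation}

\subsection{Cells and trees}
Fix $\xi\in\R^n$ with $|\xi|\geq3\theta$, and choose coordinates with $\xi=|\xi|e_n$. Let
\[
O:=\Bigl\{z\in\bigcup_{i\ {\rm good}}\tfrac12B_i:\ |\nabla w(z)-\xi|<5\eta\Bigr\}.
\]
On $O$ we have $w\approx d$, $\partial_{x_n}w\approx1$ and $\alpha\lesssim1$. Moreover $\alpha\leq\alpha_i$ on $O\cap\frac12B_i$ if $i$ is good. The map $\pi(z):=(y,w(z))$ is a local diffeomorphism on $O$, but it need not be injective.

A \emph{lift} of a set $W$ of points $(y,h)$ is a continuous function $\phi$ on $W$ with $w(x,\phi(y,h),t)=h$. We identify a lift with the set of these points $(x,\phi(y,h),t)$. Two lifts in $O$ of a connected set coincide if they agree at one point. We regard functions on a lift as functions of $(y,h)$. In $O$, the chain rule gives
\begin{equation}\label{chain}
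\phi_h\approx1,\qquad|\nabla_x\phi|\lesssim1,\qquad h|\phi_t|\lesssim\alpha,\qquad h|\nabla_{x,h}b|+h^2|b_t|\lesssim\alpha,
\end{equation}
where $b$ is any fixed smooth function of $\nabla w$, for instance $b=\phi_h$.

\begin{lemma}\label{lift}
Let $i$ be non-exceptional, $z\in\frac12B_i$, $|\nabla w(z)-\xi|\leq5\eta$ and $\pi(z)=(y,h)$. Then $\{y':\|y'-y\|\leq6nh\}\times[h/4,2h]$ has a lift through $z$. This lift lies in $\bigcup_{j\ {\rm good}}\frac12B_j$, and $|\nabla w-\nabla w(z)|\leq\eta$ on it.
\end{lemma}
\begin{proof}
Let $P(z'):=h+\nabla w(z)\cdot(X'-X)$. The set $\mathcal V:=\{z':\|y'-y\|\leq6nh,\ h/8\leq P(z')\leq4h\}$ is convex and has diameter at most $Ch\approx d_i$. Follow a segment from $z$ in $\mathcal V$ for as long as
\[
|w-P|\leq h/16,\qquad|\nabla w-\nabla w(z)|\leq\eta .
\]
Along it, $d\gtrsim w\gtrsim h$. If $K$ is large, each of its points therefore lies in some $\frac12B_j$ with $\alpha_j<\eps$. Such a $j$ is good and has $|\xi_j|\geq\theta$, so $\alpha<\eps$ and $d<2$ along the segment. Integration gives $|\nabla w-\nabla w(z)|\leq C\eps$ and $|w-P|\leq C\eps h$. For small $\eps$, the two bounds above thus persist on all of $\mathcal V$. On each maximal vertical segment of $\mathcal V$, the function $w$ then increases strictly from below $h/4$ to above $2h$. This defines the lift.
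\end{proof}

Let $I$ be a parabolic dyadic cube in the $y$-variables with side $\ell$, so that $|I|=\ell^{n+1}$. Put
\[
W_I:=\overline I\times[\ell/2,\ell],\qquad W_I^*:=\{y:\dist(y,I)\leq2\ell\}\times[\ell/4,\ell].
\]
A \emph{cell} $c$ is a lift of some $W_I$ in $O$. We write $I_c$ and $\ell_c$ for its base and side, and $\alpha_c:=\sup_c\alpha$. A cell is \emph{exceptional} if it meets $\frac12B_i$ for an exceptional $i$.

A cell has diameter $\lesssim\ell_c$ and volume $\approx\ell_c^{n+2}$, and $d\approx\ell_c$ on it. Distinct cells overlap in null sets. So each $B_i$ meets boundedly many cells. By \eqref{exc}, Proposition \ref{SF} and Lemma \ref{pack},
\begin{equation}\label{cells}
\sum_{c\ {\rm exceptional}}|I_c|+\sum_c\alpha_c^2|I_c|+\sup_N\sum_{\ell_c=2^{-N}}|I_c|\lesssim1 .
\end{equation}

A cell $c'$ is a \emph{child} of $c$ if $I_{c'}$ is a dyadic child of $I_c$ and the two cells meet. By uniqueness of lifts, a cell has at most one parent, and at most one child over each dyadic child of its base. A cell is \emph{terminal} if it is exceptional or contains a point where $|\nabla w-\xi|\geq4\eta$. It is a \emph{seed} if it is not exceptional and contains a point where $|\nabla w-\xi|\leq\eta$. Lemma \ref{lift} has three consequences.
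\begin{itemize}
\item On a seed, $|\nabla w-\xi|\leq2\eta$. In particular, seeds are not terminal.
\item On a non-exceptional terminal cell, $|\nabla w-\xi|\geq3\eta$.
\item A non-terminal cell $c$ extends to a lift of $W^*_{I_c}$ in $O$. In particular, it has a child over every dyadic child of $I_c$.
\end{itemize}

The \emph{tree} of a seed is the smallest family which contains that seed, called its root, and the children of each of its non-terminal members. Go through the seeds in order of non-increasing size, and select the tree of each seed which is not in a tree selected earlier. Every seed then belongs to a selected tree. The selected trees are disjoint, because parents are unique. From now on ``tree'' means selected tree. We write $I_S$ and $\ell_S$ for the base and side of the root of a tree $S$, and we fix a point $z_S$ in the root.

\begin{lemma}\label{trees}
$\sum_S|I_S|\lesssim1$.
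\end{lemma}
\begin{proof}
Let $m$ be a smooth function of $\nabla w$, with $0\leq m\leq1$, equal to $1$ where $|\nabla w-\xi|\leq2\eta$ and to $0$ where $|\nabla w-\xi|\geq3\eta$. Differentiating the equation for $w$ gives $\partial_tm=\operatorname{tr}(A'\nabla^2m)+O(\alpha^2/d^2)$ in $O$. Change to the variables $(Y,t)$, where $Y=(x,h)$. The first order terms which arise have size $|m_h|(|\partial_tw|+|\nabla^2w|)\lesssim\alpha^2/h^2$, and the coefficient of $m_{hh}$ is $(p-1)|\nabla w|^p\approx1$. Hence
\[
m_{hh}=b\,m_t+\sum_{j<n,\ k\leq n}b_{jk}\,m_{Y_jY_k}+O(\alpha^2/h^2),
\]
where $b$ and $b_{jk}$ are smooth functions of $\nabla w$. By \eqref{chain},
\begin{align*}
m_h&=\partial_h(hm_h)-hm_{hh},\\
hb_{jk}m_{Y_jY_k}&=\partial_{x_j}(hb_{jk}m_{Y_k})+O(\alpha^2/h),\\
2hb\,m_t&=\partial_h(h^2b\,m_t)-\partial_t(h^2b\,m_h)+h^2(b_tm_h-b_hm_t),
\end{align*}
and the last term is also $O(\alpha^2/h)$. Therefore
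\begin{equation}\label{mart}
m_h=\dv_Y\mathcal F+\partial_t\mathcal F_0+O(\alpha^2/h),\qquad|\mathcal F|+|\mathcal F_0|/h\lesssim\alpha ,
\end{equation}
where $\mathcal F$ and $\mathcal F_0$ are smooth on $O$.

Let $2^{-N}\leq\ell_S$, and let $S_N$ consist of the cells of $S$ with side at least $2^{-N}$. The bases of the minimal cells of $S_N$ partition $I_S$. The cells of $S_N$ fit together to a lift of $W:=\bigcup_{c\in S_N}W_{I_c}$. Indeed, the value at $(y,h)$ is obtained by lifting the vertical segment which descends from $(y,\ell_S)$.

Call $c\in S_N$ a boundary cell if a face of $W_{I_c}$ lies in $\partial W$. Then $I_c$ touches the boundary of a cube $J$ of side at least $\ell_c$, where $J$ is $I_S$ or the base of a minimal cell. For each $J$, the dyadic cubes with this property have total measure at most $C|J|$. Thus $\sum|I_c|\lesssim|I_S|$ over the boundary cells.

Now integrate \eqref{mart} over $W$. On the left, $m=1$ on the root and $m=0$ on non-exceptional terminal cells. On the right, the boundary terms are at most a multiple of
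\[
\sum_{\text{boundary cells}}\alpha_c|I_c|\lesssim|I_S|^{1/2}\Bigl(\sum_{c\in S}\alpha_c^2|I_c|\Bigr)^{1/2}.
\]
After absorbing, we obtain
\[
|I_S|\lesssim\sum_{c\in S\ {\rm exceptional}}|I_c|+\sum_{c\in S}\alpha_c^2|I_c|+\sum_{c\in S,\ \ell_c=2^{-N}}|I_c| .
\]
Sum over the disjoint trees with $\ell_S\geq2^{-N}$, use \eqref{cells}, and let $N\to\infty$.
\end{proof}

\subsection{The graph of a tree}
Fix a tree $S$. With the infimum taken over its non-terminal cells, let
\[
D(y)=D_S(y):=\inf_c\bigl(\ell_c+\dist(y,I_c)\bigr),\qquad T=T_S:=\{(y,h):h>0,\ D(y)\leq h\leq\ell_S\}.
\]
The function $D$ is $1$-Lipschitz. The extended lifts of a non-terminal cell and of its parent agree on their common domain. Lifting vertical segments as before, we see that all extended lifts in $S$ fit together to one lift $\phi$. If $(y,h)\in T$, there is a non-terminal $c$ with $\ell_c+\dist(y,I_c)<2h$. Passing to an ancestor if necessary, we get $h\leq\ell_c<2h$ and $\dist(y,I_c)<2\ell_c$. So $\phi$ is defined and smooth on $T$.

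\begin{lemma}\label{graph}
There is a regular Lip(1,1/2) function $\psi_S$, with constants $\lesssim1$, such that $|\psi_S(y)-\phi(y,h)|\lesssim h$ on $T$.
\end{lemma}
\begin{proof}
For two points of $T$ we have
\begin{equation}\label{coarse}
|\phi(y,h)-\phi(y',h')|\lesssim\min\{\ell_S,\ h+h'+\|y-y'\|\}.
\end{equation}
To see this, move vertically to the height on the right side, then horizontally, and use \eqref{chain}. The path stays in $T$ or on the top face of $W^*_{I_S}$.

Put $\psi_0(y):=\phi(y,D(y))$ where $D\leq\ell_S$, understood as a limit where $D=0$. Elsewhere let $\psi_0$ equal a fixed value of $\phi$ on $T$. Take a Whitney partition of unity $\{\chi_k\}$ on $\{D>0\}$, adapted to balls with centers $y_k$ and radii $D(y_k)/10$. Set $\psi:=\sum\psi_0(y_k)\chi_k$ on $\{D>0\}$ and $\psi:=\psi_0$ on $\{D=0\}$. By \eqref{coarse},
\[
|\psi-\psi_0|\lesssim D,\qquad\osc\psi\lesssim\ell_S,\qquad|\nabla_x\psi|+D|\psi_t|\lesssim1\ \text{ on }\{D>0\}.
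\]
These bounds and \eqref{coarse} show that $\psi_S:=\psi$ is Lip(1,1/2) and that $|\psi-\phi|\lesssim h$ on $T$.

It remains to check \eqref{Str} on a ball $B\times J$ of radius $r$. Extend $\alpha(y,h)$ by zero outside $T$. By \eqref{coarse}, the lift of $T\cap(B\times J\times(0,5r))$ lies in a cylinder of radius $Cr$ centered on $E$. Proposition \ref{SF} and a change of variables give
\begin{equation}\label{CT}
\int_{B\times J}\int_0^{5r}\alpha(y,h)^2\,\frac{dh}h\,dy\lesssim r^{n+1}.
\end{equation}
Let $y=(x,t)$, $y'=(x,s)$ and $\rho:=|t-s|^{1/2}$. If $\rho\leq D(y)/2$, then $|\psi(y)-\psi(y')|\lesssim\rho^2/D(y)$. If $3\rho\geq\ell_S$, then $|\psi(y)-\psi(y')|\lesssim\ell_S$. In each case, the $s$-integral in \eqref{Str} over such pairs is bounded.

For the remaining pairs, $D\leq3\rho<\ell_S$ on the segment from $y$ to $y'$. By \eqref{chain}, $\tilde\phi:=\phi-h\phi_h$ satisfies $|\tilde\phi_h|+h|\tilde\phi_t|\lesssim\alpha$. Hence
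\[
|\psi(y)-\psi(y')|\lesssim D(y)+D(y')+\int_0^{3\rho}\bigl(\alpha(y,h)+\alpha(y',h)\bigr)dh+\frac1\rho\Bigl|\int_t^s\alpha(x,\tau,3\rho)\,d\tau\Bigr| .
\]
Note that $ds/|t-s|^2=2\rho^{-3}d\rho$. The first two terms contribute $O(r^{n+1})$ to the integral in \eqref{Str}, since $3\rho\geq\max\{D(y),D(y')\}$. The third is controlled by Hardy's inequality and \eqref{CT}. The square of the last is at most $|\int_t^s\alpha(x,\tau,3\rho)^2d\tau|$, and this is controlled by Fubini's theorem and \eqref{CT}.
\end{proof}

Let $\Gamma_S$ be the graph of $\psi_S$. If $c\in S$ is non-terminal, then $D\leq\ell_c$ on $\overline{I_c}$. So for $z\in c$,
\begin{equation}\label{near}
\dist(z,\Gamma_S)\lesssim\ell_c,\qquad\|z-z_S\|\lesssim\ell_S .
\end{equation}
Since $d\approx h$ on lifts, the part of $\Gamma_S$ above $\{D_S=0\}$ lies in $E$.

\subsection{Summary}
Carry out the construction for each $\xi$ in a finite $\eta$-dense subset of $\{\xi:3\theta\leq|\xi|\leq\sup|\nabla w|\}$, of cardinality $\lesssim1$. To each tree attach the triple $(\Gamma_S,z_S,\ell_S)$. To each exceptional $i$ attach $(P_i,z_i,d_i)$, where $P_i$ is a hyperplane through $z_i$ parallel to the $t$-axis. List all these triples as $(\Gamma_k,\hat z_k,\rho_k)$. By \eqref{exc} and Lemma \ref{trees},
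\begin{equation}\label{sum}
\sum_k\rho_k^{n+1}\lesssim1 .
\end{equation}
Lemma \ref{lift} also gives the following alternative.
\begin{enumerate}
\item[$(*)$] If $0<d(z)<3$ and $|\nabla w(z)|\geq3\theta$, then either $z$ lies in a seed, or there is an exceptional $j$ with $d_j\approx d(z)$ and $\|z-z_j\|\lesssim d(z)$.
\end{enumerate}

\begin{proposition}\label{corona}
Assume \eqref{H} and let $\delta\in(0,1)$. There are regular Lip(1,1/2) graphs $\Gamma_k$ and cylinders $Q_k$, of radii $r_k$, with $\sum r_k^{n+1}\leq C$ and with the following property. If $z\in E$, $0<r\leq1$ and $\sup_{C(z,r)}u>\delta r$, then for some $k$,
\[
C(z,r)\subset Q_k,\qquad\dist(z,\Gamma_k)\leq Cr .
\]
The constant $C$ and the constants of the graphs depend only on $n,p,L,\delta$.
\end{proposition}
\begin{proof}
Take $\theta$ from Lemma \ref{nondeg}, $\eta=\theta/20$, and $Q_k:=C(\hat z_k,C\rho_k)$ with $C$ large. Let $i$ be given by Lemma \ref{nondeg}. If $i$ is bad, it is exceptional, and we use its triple. Otherwise $|\nabla w(z_i)|\geq3\theta$, and we apply $(*)$ and \eqref{near} at $z_i$.
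\end{proof}

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}\label{S6}
\subsection{Proof of Theorem \ref{T1}}
\emph{Step 1: the set $Z$.} Put in $Z$ all points where $\mu$ has infinite upper density. By Lemma \ref{growth}, $u$ grows at most linearly from every other zero. These zeros are therefore covered by the compact sets
\[
\{z\in\overline{C(z_1,\rho)}:\ u\leq L\|\cdot-z\|\text{ in }C(z_1,20\rho)\},
\]
with $z_1,\rho,L$ rational and $C(z_1,20\rho)\Subset U$. So it suffices to consider points of a set $E$ as in \eqref{H}.

Perform the construction of Section \ref{S5} for all rational $\theta$ and $\eta$. After enlarging $Z$ by an $\cH$-null set, every $z_0\in E\setminus Z$ has the following properties.
\begin{enumerate}
\item $\mu(C(z_0,r)\setminus E)=o(r^{n+1})$.
\item For all $\theta,\eta$ and $N$, the point $z_0$ lies in only finitely many $C(\hat z_k,N\rho_k)$.
\item If $z_0\in\Gamma_S$ and $D_S(y_0)=0$, then $y_0$ is a density point of $\{D_S=0\}$, a point of differentiability of $\psi_S$, and a Lebesgue point of $\nabla_x\psi_S$.
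\end{enumerate}
Here (2) follows from \eqref{sum}. Fix such a point and write $u_r:=u_{z_0,r}$.

\emph{Step 2: compactness.} Every sequence $r\to0$ has a subsequence along which $d(z_0+r\,\cdot)/r$ converges locally uniformly to $\dist(\cdot,E_\infty)$, for a closed set $E_\infty\ni0$. By (1), the Riesz measures of $u_r$ tend to zero locally in $E_\infty^c$. By Lemma \ref{repl} and \eqref{reg}, a further subsequence of $u_r$ converges in $L^p_{\rm loc}(E_\infty^c)$, together with the gradients, to a solution $u_\infty\leq L\dist(\cdot,E_\infty)$. Set $u_\infty:=0$ on $E_\infty$. By Lemma \ref{cacc}, the integral of $|\nabla u_r|^p$ over a bounded part of $\{\dist(\cdot,E_\infty)<s\}$ is eventually $O(s)$. So the convergence holds in $L^p_{\rm loc}(\R^{n+1})$. We call $(u_\infty,E_\infty)$ a blow-up.

Near a point $z\notin E_\infty$, the rescaled replacements $v_i$ and their gradients converge uniformly to $u_\infty$ and $\nabla u_\infty$, and $\mu_i\to0$. By \eqref{lin},
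\begin{equation}\label{wconv}
\nabla w(z_0+rz)\to\nabla u_\infty(z)
\end{equation}
provided that $z_0+rz$ eventually lies in an active $B_i$. This is the case if $|\nabla u_\infty(z)|>\theta$.

\emph{Step 3: classification.} Let $(u_\infty,E_\infty)$ be a blow-up along $r_k$. Suppose that $\xi_*:=\nabla u_\infty(z_*)\neq0$ at some $z_*\notin E_\infty$. Fix $\theta<|\xi_*|/4$ and any $\eta$. By \eqref{wconv}, $(*)$ applies to $z_0+r_kz_*$ for large $k$. By (2), its second alternative occurs for only finitely many $k$. So these points lie in seeds of side comparable to $r_k$. By \eqref{near} and (2), these seeds belong to finitely many trees. Passing to a subsequence, they belong to one tree $S$. Then $z_0\in\Gamma_S$ and $D_S(y_0)=0$.

By (3), $\Gamma_S$ has a tangent plane at $z_0$, and $D_S(y)=o(\|y-y_0\|)$. Translate this plane to the origin, and let $\Pi$ be the open half-space above it. By \eqref{chain} and Lemma \ref{graph}, on $T_S$,
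\[
ch-CD_S(y)\leq\phi(y,h)-\psi_S(y)\leq Ch .
\]
It follows that $z_*\in\Pi$. By the intermediate value theorem, it also follows that for every $z\in\Pi$ and \emph{all} small $r$, the point $z_0+rz$ lies on the lift of $T_S$, at a level $h$ comparable to $r$. Hence, for \emph{every} blow-up $(u'_\infty,E'_\infty)$, we have $\Pi\cap E'_\infty=\emptyset$ and, by \eqref{wconv},
\[
|\nabla u_\infty'-\xi_*|\leq10\eta\quad\text{in }\Pi .
\]
Moreover $\partial\Pi\subset E'_\infty$, by (3) and because $\Gamma_S$ lies in $E$ above $\{D_S=0\}$.

In particular, $\Pi$ is the component of $E_\infty^c$ which contains $z_*$, so it does not depend on $\eta$. Letting $\eta\to0$, we conclude that $\Pi=\{\xi_*\cdot X>0\}$ and that every blow-up equals $\xi_*\cdot X$ in $\Pi$. On a component of $E_\infty^c$ where $\nabla u_\infty\equiv0$, the function $u_\infty$ is constant, hence zero. Two disjoint half-spaces with $0$ on their boundaries are opposite. So $u_\infty$ has the form in (a), and every other blow-up agrees with it on $\{u_\infty>0\}$. By symmetry, the limit function is unique. This proves (a), and shows that $R$ is covered by the graphs $\Gamma_S$.

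\emph{Step 4: the measure.} By (a) and \eqref{riesz}, the Riesz measures of $u_r$ converge weakly to $(a_+^{p-1}+a_-^{p-1})\sigma|_{\{\nu\cdot X=0\}}$. Thus the density of $\mu$ is positive and finite on $R$, and zero outside $R\cup Z$. This gives $\mu|_R\ll\cH$ and the last claim of (b). If $z_0\in R$ and $S$ is as in Step 3, then by (3),
\[
\frac{\mu(C(z_0,r))}{\sigma(\Gamma_S\cap C(z_0,r))}\to a_+^{p-1}+a_-^{p-1}.
\]
Differentiation of measures on each $\Gamma_S$ completes the proof of (b).

\emph{Step 5: non-tangential limits.} Let $z_k'\to z_0$ as in (c), and let $r_k:=\|z_k'-z_0\|$. We may assume that $r_k^{-1}(z'_k-z_0)\to z_*$. The functions $u_{r_k}$ are uniformly bounded solutions in $C(z_*,c/2)$. By \eqref{reg} and (a), $\nabla u_z$ with $z=z_0$ is continuous near $z_*$, and $\nabla u_{r_k}$ converges to it uniformly there. This proves (c).\qed

\subsection{Proof of Theorem \ref{T2}}
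We verify \eqref{JN}. By scaling, consider $\Delta(z_0,40)$, with $u$ and $G$ as in \eqref{charged}. By Lemma \ref{cacc}, $\mu(C(z_0,50))\lesssim1$. Remove from $G$ all points $z$ such that, for some $s\leq10$,
\[
\mu(C(z,s))>\Lambda s^{n+1}\qquad\text{or}\qquad\cH(G\cap C(z,s))<\Lambda^{-1}s^{n+1}.
\]
By Vitali's lemma and the ADR condition, these points have measure at most $C/\Lambda$. For large $\Lambda$, what remains contains a compact set $E$, inside a cylinder of radius $1$, with $\cH(E)\gtrsim1$. For $z\in E$ and $s\leq10$ we have $\mu(C(z,s))\approx s^{n+1}$, and in particular $u(z)=0$. Lemmas \ref{growth} and \ref{cacc} give $L'$ and $\delta$, depending only on $n,p,M,L$, such that
\begin{equation}\label{two}
u\leq L'\dist(\cdot,E),\qquad\sup_{C(z,s)}u>\delta s\quad(z\in E,\ 0<s\leq1).
\end{equation}
So Proposition \ref{corona} applies, after a translation, to every $(z,s)\in E\times(0,1]$. It remains to prove that
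\begin{equation}\label{one}
\iint_{\{(z,s):\ z\in\Sigma,\ C(z,s)\subset Q,\ \dist(z,\Gamma)\leq Ks\}}\beta_\Sigma(z,s)^2\,\frac{ds}s\,d\cH(z)\lesssim\rho^{n+1}
\end{equation}
for a regular graph $\Gamma$, a cylinder $Q$ of radius $\rho$, and $K\geq1$. Summing \eqref{one} over the pairs $(\Gamma_k,Q_k)$ then gives \eqref{JN}.

The proof of \eqref{one} follows \cite{DS1}. Let $e:=\dist(\cdot,\Gamma)$, let $(z,s)$ be as in \eqref{one}, and let $P$ be a hyperplane. If $z'\in\Delta(z,s)$ and $\dist(z',P)-2e(z')>\lambda>0$, then $\dist(\cdot,P)>\lambda$ on $\Gamma\cap C(z',2e(z'))$. This set has measure $\gtrsim e(z')^{n+1}$. Applying Vitali's lemma to the points with $e(z')>0$, and noting that the others lie in $\Gamma$, we get
\[
\cH\bigl(\Delta(z,s)\cap\{\dist(\cdot,P)-2e>\lambda\}\bigr)\lesssim\cH\bigl(\Gamma\cap C(z,5Ks)\cap\{\dist(\cdot,P)>\lambda\}\bigr).
\]
Integrating in $\lambda$ gives
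\[
\beta_\Sigma(z,s)^2\lesssim\fint_{\Gamma\cap C(z,2Ks)}\beta_\Gamma(\cdot,7Ks)^2\,d\cH+\fint_{\Delta(z,s)}\frac{e^2}{s^2}\,d\cH .
\]
By Fubini's theorem and \eqref{UR} for $\Gamma$, the first term contributes $O(\rho^{n+1})$ to \eqref{one}. Since $e\leq(K+1)s$ on $\Delta(z,s)$, the second contributes at most a multiple of
\[
\int_{\Sigma\cap Q\setminus\Gamma}e^2\int_{e/(K+1)}^\infty\frac{ds}{s^3}\,d\cH\lesssim\rho^{n+1}.
\]
This proves \eqref{one} and the theorem.\qed

\subsection{Proof of Corollary \ref{C1}}
After rescaling, \eqref{two} holds whenever $E$ is a small closed surface ball in $C(z_0,r_0/4)$. In case (ii) this is the hypothesis, and in case (i) it follows from Lemmas \ref{growth} and \ref{cacc}. The argument above gives \eqref{JN} for these balls.\qed

\section{Proof of Theorem \ref{T3}}\label{S7}
In this section $p>2$ and $\Omega=\{x_n>\psi(y)\}$, where $\psi$ is Lip(1,1/2) with constant $b_1$.

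\subsection{A logarithmic estimate}
\begin{lemma}\label{log}
Let $[\psi]\leq b_2$ and $0<\rho<1$. There are $c_0=c_0(n,b_1)\in(0,1)$ and $\Lambda_0=\Lambda_0(n,p,b_1,b_2,\rho)$ with the following property. Let $\bar z=(\bar x,\bar x_n,\bar t)$ satisfy $C(\bar z,\rho)\subset\Omega$ and $\bar x_n-\psi(\bar y)\leq1/\rho$. Let $v\geq0$ be a supersolution in $\Omega\cap\{\|y-\bar y\|<\rho,\ x_n<\bar x_n+\rho\}$, with $v\geq\Lambda_0$ on $C(\bar z,\rho)$. Then
\[
\limsup_{s\downarrow0}s^{-1}v(x,\psi(y)+s,t)\geq1
\]
on at least half of the ball $\{\|y-\bar y\|<c_0\rho\}$.
\end{lemma}
\begin{proof}
Implicit constants depend on $n,p,b_1,b_2,\rho$, but not on the parameters $\Lambda$ and $\tau$ below.

\emph{Step 1: an adapted distance.} Let $P_s$ be convolution with a smooth, even, parabolic approximate identity supported in $\{\|y\|<s\}$. For small $\gamma=\gamma(n,b_1)$ put
\[
\Theta(y,\zeta):=\zeta+2P_{2\gamma\zeta}\psi(y)-P_{\gamma\zeta}\psi(y),\qquad\Xi(y,\zeta):=\frac1\gamma\int_{\gamma\zeta}^{2\gamma\zeta}\partial_tP_s\psi(y)\,ds .
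\]
Then $1/2\leq\Theta_\zeta\leq2$, and $x_n=\Theta(y,\zeta)$ defines coordinates $(y,\zeta)$, $\zeta>0$, on $\Omega$. This is a variant of the change of variables in \cite{HL}, with the mollifiers combined so that $\Theta_t=\Xi_\zeta$. Since $P_s$ reproduces affine functions of $x$,
\[
|\Theta_\zeta-1|+\zeta|\nabla^2_{x,\zeta}\Theta|+\zeta|\Theta_t|+|\Xi|\lesssim\beta:=\beta_\psi(y,\zeta)\lesssim1 .
\]
Recall that $\beta^2\,dy\,d\zeta/\zeta$ is a Carleson measure. Let $N:=(-\nabla_x\Theta,1)$, $\omega:=|N|^{-p/(p-1)}$ and $h:=\omega\zeta\approx\zeta$. With $\nabla h$ and $\partial_th$ taken in the original variables,
\begin{equation}\label{gh}
\nabla h=\omega N+O(\beta),\qquad A(\omega N)=N/|N|^2 .
\end{equation}
If $\omega'$ denotes the gradient of $\omega$ as a function of $\nabla_x\Theta$, then
\begin{equation}\label{ht}
\begin{aligned}
\Theta_\zeta\,\partial_th&=\zeta\Theta_\zeta\,\omega'\cdot\nabla_x\Theta_t-(\omega+\zeta\omega_\zeta)\Theta_t\\
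&=\dv_x(\zeta\Theta_\zeta\Theta_t\,\omega')-\partial_\zeta(\omega\Xi)+O(\beta^2/\zeta).
\end{aligned}
\end{equation}

\emph{Step 2: the test function.} Let $\bar\zeta$ be the value of $\zeta$ at $\bar z$. Let $\chi(y)$ be a cutoff equal to $1$ for $\|y-\bar y\|\leq c_0\rho$ and to $0$ for $\|y-\bar y\|\geq2c_0\rho$. For small $\tau$, let $\varphi(\zeta)$ increase from $0$ to $1$ on $[\tau,2\tau]$, equal $1$ up to $\bar\zeta$, and decrease to $0$ on $[\bar\zeta,\bar\zeta+c_0\rho]$. We fix $c_0$ so small that this last layer, over the support of $\chi$, lies in $C(\bar z,\rho/2)$. Put $\Psi:=(\chi\varphi)^p$ and $m:=\zeta+1_{\{\tau\leq\zeta\leq2\tau\}}$. All integrals below are over the support of $\Psi$, where
\[
\zeta|\nabla\Psi|\lesssim m\Psi^{(p-1)/p},\qquad\zeta^2|\partial_t\Psi|\lesssim m\lesssim1,\qquad\int\frac{m+\beta^2}\zeta\lesssim1 .
\]
For $\Lambda>1$ and $s\geq0$ define
\[
\bar s:=\min\{\max\{s,1\},\Lambda\},\quad\Phi(s):=\bar s^{1-p}-\Lambda^{1-p},\quad\Phi_1(s):=\int_0^s\Phi,\quad\Phi_2(s):=\Phi_1(s)-s\Phi(s).
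\]
Because $p>2$, we have $0\leq\Phi_2\leq\Phi_1\leq1+1/(p-2)$.

From now on $s:=v/h$, $\phi:=\log\bar s$ and $Y:=h\nabla\phi$. On $\{1<s<\Lambda\}$ we have $\nabla v=s(\nabla h+Y)$, and elsewhere $Y=0$ a.e. Formally, $\Phi(s)\partial_tv=\partial_t(h\Phi_1(s))-\Phi_2(s)\partial_th$. Testing with $\Phi(s)\Psi\geq0$, which is justified by mollifying $v$ in time, we obtain
\begin{equation}\label{test}
(p-1)\int\Psi\,A(\nabla h+Y)\cdot\nabla\phi\leq\int\Phi|\nabla v|^{p-1}|\nabla\Psi|+\int h\Phi_1|\partial_t\Psi|-\int\Phi_2\Psi\,\partial_th .
\end{equation}

\emph{Step 3: the right side of \eqref{test}.} On a Whitney cylinder of radius $r\approx\zeta$, Caccioppoli's inequality for the subsolution $(Cr-v)_+$ bounds the mean of $|\nabla v|^p1_{\{s\leq1\}}$ by a constant. So $\{s\leq1\}$ contributes $O(1)$ to the first integral. On $\{s>1\}$ we have $\Phi|\nabla v|^{p-1}\lesssim1+|Y|^{p-1}$. The second integral is $O(1)$. In the third we use $dz=\Theta_\zeta\,dy\,d\zeta$ and \eqref{ht}, and integrate by parts. Here $|\nabla[\Phi_2(s)]|=(p-1)\bar s^{2-p}|\nabla\phi|\lesssim|Y|/\zeta$. Altogether, the right side of \eqref{test} is at most
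\[
C+C\int\bigl(m\Psi^{(p-1)/p}|Y|^{p-1}+\beta\Psi|Y|\bigr)\zeta^{-1}.
\]

\emph{Step 4: the left side of \eqref{test}.} By \eqref{gh}, the strong monotonicity of $A$ and Young's inequality,
\[
\bigl(A(\nabla h+Y)-A(\omega N)\bigr)\cdot Y\geq c(|Y|^2+|Y|^p)-C\beta^2 .
\]
With $B:=-\Theta_\zeta\nabla_x\Theta/|N|^2$, a change of variables gives
\[
\int\Psi\,A(\omega N)\cdot\nabla\phi\,dz=\int\Psi\,(\phi_\zeta+B\cdot\nabla_x\phi)\,dy\,d\zeta .
\]
Integrating by parts in $\zeta$ and then in $x$,
\[
\Bigl|\int\Psi B\cdot\nabla_x\phi\Bigr|=\Bigl|\int\zeta\bigl(\dv_x(\Psi B)\,\phi_\zeta-\partial_\zeta(\Psi B)\cdot\nabla_x\phi\bigr)\Bigr|\lesssim\int(\beta\Psi+m\Psi^{1/2})\frac{|Y|}\zeta .
\]

\emph{Step 5: conclusion.} By Young's inequality, all error terms containing $Y$ are absorbed by $c\int\Psi(|Y|^2+|Y|^p)/\zeta$, at the cost of a constant. We are left with
\[
\int(\log\Lambda-\phi)\,\Psi_\zeta\,dy\,d\zeta=\int\Psi\phi_\zeta\,dy\,d\zeta\leq C .
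\]
Take $\Lambda_0:=3\Lambda/\rho$. Then $\phi=\log\Lambda$ on the upper layer, so only the layer $\tau\leq\zeta\leq2\tau$ contributes on the left, and there the integrand is non-negative. Let $\tau\to0$. By Fatou's lemma, the points $y$ with $\chi(y)=1$ and $\limsup_{\zeta\to0}v/h<\sqrt\Lambda$ form a set of measure at most $2C/\log\Lambda$. Since $h\approx x_n-\psi(y)$, the lemma follows on taking $\Lambda$ large.
\end{proof}

We also need continuity at the boundary. Recall from \cite{KiLi} that a bounded function is $p$-subparabolic if it is upper semicontinuous and obeys the comparison principle with solutions on cylinders. Subsolutions are $p$-subparabolic.

\begin{lemma}\label{holder}
Let $z\in\Sigma$. Let $u$ be $p$-subparabolic in $C(z,1)$, with $0\leq u\leq M$ and $u=0$ outside $\Omega$. Then $u\leq Cr^\gamma$ on $C(z,r)$ for $r\leq1$, where $C$ and $\gamma>0$ depend only on $n,p,b_1,M$.
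\end{lemma}
\begin{proof}
Let $z=0$, $m(r):=\sup_{C_r}u$ and $X_1:=-re_n/4$. For small $\kappa=\kappa(b_1)$, $u$ vanishes on $B(X_1,\kappa r)\times(-2\kappa^2r^2,2\kappa^2r^2)$. Consider a Barenblatt solution $\mathcal B$, centered at $X_1$, which initially has height $m(r)$ and support of radius $\kappa r$. After a time $Cm(r)^{2-p}r^p$, its support has radius $r/2$ and $\mathcal B\geq c\,m(r)$ on $B(0,\kappa r)$. If $m(r)\geq C'r$, this time is less than $\kappa^2r^2$. Comparing $u$ with time translates of $m(r)-\mathcal B$, we get $m(\kappa r)\leq\max\{(1-c)m(r),C'r\}$. Now iterate.
\end{proof}

\subsection{Proof of Theorem \ref{T3} (a)}
Extend $u$ by zero and apply Theorem \ref{T1}. At $\sigma$-a.e. point of $\Sigma\cap U$, the blow-up vanishes below the tangent plane. So the non-tangential limit of $\nabla u$ exists and is normal to $\Sigma$. On $\Sigma\cap U$, define $a:=|\nabla u|$ at these points, $a:=\infty$ where $\mu$ has infinite upper density, and $a:=0$ on the remaining set, which is null for both $\sigma$ and $\mu$. Then $d\mu=a^{p-1}d\sigma$ on $\{a<\infty\}$.

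By translation and scaling, assume that $0\in\Sigma$, $C_4\subset U$ and $u\leq M$ on $C_4$. We claim that there are $c\in(0,1/2)$ and $K,C\geq1$, depending only on $n,p,b_1$, such that for all large $\lambda$,
\begin{equation}\label{gl}
\mu(O_\lambda)\leq C\lambda^{p-1}\sigma(O_{c\lambda}),\qquad O_\lambda:=\{a>\lambda\}\cap\Delta(0,1+KM/\lambda).
\end{equation}
Assume this for the moment. For $\Lambda>1$,
\[
\mu(O_{\Lambda\lambda})\leq C\lambda^{p-1}\sigma(O_{c\lambda})\leq Cc^{1-p}\mu(O_{c\lambda}\setminus O_{\Lambda\lambda})+C\Lambda^{1-p}\mu(O_{\Lambda\lambda}).
\]
Fix $\Lambda$ with $C\Lambda^{1-p}\leq1/2$. Then $\mu(O_{\Lambda\lambda})\leq\kappa\,\mu(O_{c\lambda})$ with $\kappa=\kappa(n,p,b_1)<1$. Hence $\mu(O_\lambda)=O(\lambda^{-\eps})$ for some $\eps=\eps(n,p,b_1)>0$. This shows that $\mu(\{a=\infty\}\cap C_1)=0$ and that $a\in L^q(\Delta(0,1),\sigma)$ for $q<p-1+\eps$, which proves (a).

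To prove \eqref{gl}, let $Q^\lambda(z,r):=B(X,r)\times(t-\lambda^{2-p}r^2,t+\lambda^{2-p}r^2)$. For fixed $\lambda$ these are the balls of a metric. Let $z\in O_\lambda$. Then $\sup_{Q^\lambda(z,r)}u>\lambda r$ for arbitrarily small $r$. This follows from Theorem \ref{T1} (a) if $a(z)<\infty$, and from Lemma \ref{cacc} if $a(z)=\infty$. Let $r$ be the largest radius at most $1$ with $\sup_{Q^\lambda(z,r)}u\geq\lambda r$. Then $r\leq M/\lambda$. The function
\[
\tilde u(X',t'):=(\lambda r)^{-1}u(X+rX',t+\lambda^{2-p}r^2t')
\]
solves \eqref{eq} above the graph of the correspondingly rescaled function $\tilde\psi$, and
\[
\sup_{C_1}\tilde u=1,\qquad\sup_{C_s}\tilde u\leq s\quad(1\leq s\leq\lambda/M).
\]
The spatial Lipschitz constant of $\tilde\psi$ is at most $b_1$, and its H\"older constant in time is at most $b_1\lambda^{(2-p)/2}$. Also $[\tilde\psi]\leq C\lambda^{2-p}[\psi]$, as one sees by covering the spatial ball in \eqref{Str} with balls smaller by the factor $\lambda^{(2-p)/2}$. The last two quantities tend to zero as $\lambda\to\infty$, uniformly in $z$.

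Choose $(X_1,t_1)\in\overline{C_1}$ with $\tilde u(X_1,t_1)=1$. By Lemma \ref{holder} and \eqref{reg}, there is a small $\rho=\rho(n,p,b_1)$ such that $C((X_1,t_1),4\rho)$ lies above the graph and $\tilde u\geq1/2$ on it. For any fixed $T$ and large $\lambda$, the cylinder $B(X_1,3\rho)\times[t_1,t_1+T]$ also lies above the graph. For small $c_1=c_1(n,p,\rho)$, the function
\[
2c_1(1+t-t_1)^{-1/(p-2)}\bigl(1-|X-X_1|^2/(4\rho^2)\bigr)^2
\]
is a subsolution for $|X-X_1|<2\rho$ and $t>t_1$. Indeed, its $p$-Laplacian is non-negative near the lateral boundary, and elsewhere the negative time derivative dominates. By comparison,
\[
\tilde u\geq c_1(1+t-t_1)^{-1/(p-2)}\quad\text{on }B(X_1,\rho)\times[t_1,t_1+T].
\]

Let $\Lambda_0$ be given by Lemma \ref{log} with $b_2=1$, and let $k:=(\Lambda_0/c_1)^{p-2}$. For $0\leq\tau\leq2\rho^2$ put
\[
t(\tau):=t_1+e^{k\tau}-1,\qquad v(X,\tau):=t'(\tau)^{1/(p-2)}\,\tilde u(X,t(\tau)),
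\]
and take $T:=e^{2k\rho^2}$. Then $\partial_\tau v-\dv A(\nabla v)=kv/(p-2)\geq0$ above the graph of $\hat\psi(x,\tau):=\tilde\psi(x,t(\tau))$, and $v\geq\Lambda_0$ on $C((X_1,\rho^2),\rho)$. Extend $t(\tau)$ affinely to a bi-Lipschitz map of $\R$. Its constants do not depend on $\lambda$. So for large $\lambda$, $\hat\psi$ is Lip(1,1/2) with constant $b_1$, and $[\hat\psi]\leq1$. Thus Lemma \ref{log} applies to $v$ at $(X_1,\rho^2)$.

Undo the changes of variables, and use the non-tangential convergence of $\nabla u$ along vertical lines. We obtain $c$ and $K$ such that
\[
\sigma\bigl(\{a>c\lambda\}\cap Q^\lambda(z,Kr)\bigr)\geq c\lambda^{2-p}r^{n+1}.
\]
On the other hand, Lemma \ref{cacc} for $\tilde u$ gives $\mu(Q^\lambda(z,5Kr))\leq C\lambda r^{n+1}$. Since $c<1/2$, the cylinder $Q^\lambda(z,Kr)$ lies in $C(0,1+KM/(c\lambda))$. Vitali's lemma for these cylinders proves \eqref{gl}.\qed

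\subsection{Proof of Theorem \ref{T3} (b)}
If all surface balls are $(p,L)$-charged, then $\Sigma$ satisfies \eqref{UR} by Theorem \ref{T2}, so it is regular.

Conversely, let $\Sigma$ be regular. By translation and scaling it suffices to consider $\Delta(0,1)$. Let $H:=10b_1$, $\rho:=1/(2H)$ and $Q:=\{\|y\|<4,\ |x_n|<2H\}$. Take $\Lambda_0$ from Lemma \ref{log}. The subsolution $u_0:=\Lambda_0(x_n-H)_+$ vanishes near $\Sigma\cap\overline Q$. Let $u$ be the lower Perron solution in $\Omega\cap Q$ with boundary data $u_0$. It solves \eqref{eq} by \cite{KiLi}, and $u_0\leq u\leq\Lambda_0H$.

The positive parts of the functions in the lower Perron class, extended by zero, are $p$-subparabolic in $Q$ by the pasting lemma \cite{BBGP}. Applying Lemma \ref{holder} to them shows that $u$ vanishes continuously on $\Delta(0,2)$. So $u$, extended by zero, is admissible in $C_2$. Apply Lemma \ref{log} at $\bar z=(0,H+2,0)$. Together with part (a), it gives a set $G\subset\Delta(0,1)$ with $\sigma(G)\gtrsim1$ on which $d\mu/d\sigma=|\nabla u|^{p-1}\geq1$. This is \eqref{charged}.\qed

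\end{document}
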